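\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Concentration on degenerate submanifolds]{Nonlinear Schr\"odinger equation without symmetry: solutions concentrating on degenerate submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct positive solutions of
\[
 -\e^2\Delta u+V(x)u=u^p,\qquad x\in\R^N,
\]
that concentrate on a closed submanifold of dimension $k$, $1\le k\le N-1$, with no symmetry and no nondegeneracy assumption. For a real-analytic potential, every strict local minimizer of the weighted volume of Ambrosetti, Malchiodi and Ni is a concentration set. For a smooth potential and $N\le 7$, every annular well of the weighted area contains a concentration hypersurface. The solutions exist for all $\e$ in a set of density one at $0$. Away from the concentration set, $V$ may be unbounded or may vanish.
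\end{abstract}

\maketitle

\section{Introduction}

In the semiclassical regime, standing waves of the focusing nonlinear Schr\"odinger equation are described by the problem
\begin{equation}\label{NLS}
 -\e^2\Delta u+V(x)u=u^p,\qquad u>0\quad\text{in }\R^N,
\end{equation}
where $\e>0$ is small. A solution concentrating on a closed $k$-dimensional submanifold $\Sigma$ should look, in each normal space, like a ground state in dimension $n:=N-k$. To leading order, its energy is then proportional to $\e^n\M(\Sigma)$, where
\[
 \M(\Sigma):=\int_\Sigma V^\sigma,\qquad \sigma:=\frac{p+1}{p-1}-\frac n2,
\]
is the \emph{weighted volume}. Throughout the paper, $p>1$, and $p<\frac{n+2}{n-2}$ if $n\ge3$.

For radial potentials, Ambrosetti, Malchiodi and Ni \cite{AMN} found solutions concentrating on spheres at the strict local extrema of $r^{N-1}V(r)^\sigma$. Decaying potentials were treated in \cite{AR}. Bonheure, Di Cosmo and Van Schaftingen \cite{BDVS} showed that, under symmetry assumptions, a well of the weighted volume suffices to produce concentration on a $k$-sphere. They need no nondegeneracy, and they allow $V$ to have compact support.

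It was conjectured in \cite{AMN} that symmetry is unnecessary, at least along a sequence of values of $\e$ and for nondegenerate submanifolds. This was proved for plane curves in \cite{DKW}, for curves in any dimension in \cite{MMM}, for hypersurfaces in \cite{WWY}, and finally in general.

\begin{theorem}[Mahmoudi--S\'anchez--Yao \cite{MSY}]\label{ThMSY}
Let $V$ be smooth and bounded between two positive constants. If the closed submanifold $\Gamma$ is a nondegenerate critical point of $\M$, then \eqref{NLS} has solutions concentrating on $\Gamma$ along a sequence $\e_j\to0$.
\end{theorem}

To our knowledge, all the constructions without symmetry assume nondegeneracy, including recent ones such as \cite{DWY}. For concentration at points, that hypothesis was removed long ago \cite{DF,Li}. The variational methods used there do not carry over, since the Morse index of the solutions now tends to infinity. Moreover, existence theorems for minimal submanifolds do not provide nondegenerate ones, so Theorem~\ref{ThMSY} does not tell whether a given well of $\M$ contains a concentration set. The purpose of this paper is to remove the nondegeneracy hypothesis.

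For $a>0$, let $w_a$ be the positive radial decaying solution of $-\Delta w+aw=w^p$ in $\R^n$. We say that $u_\e$ \emph{concentrates on} $\Sigma_\e$ if
\[
 \sup_{x\in\R^N}\Bigl|u_\e(x)-w_{V(y)}\Bigl(\frac{\abs{x-y}}\e\Bigr)\Bigr|\to0\qquad\text{as }\e\to0,
\]
where $y$ is any point of $\Sigma_\e$ nearest to $x$. A set $\mathcal S\subset(0,\infty)$ has \emph{density one} if $\abs{\mathcal S\cap(0,r)}/r\to1$ as $r\to0$. We always assume that $V\in C(\R^N)$ is nonnegative and that
\begin{equation}\label{G}\tag{$\mathcal G$}
 \text{either }\ N\ge3\text{ and }p>\tfrac N{N-2},\qquad\text{or }\ \liminf_{\abs x\to\infty}\abs x^2V(x)>0.
\end{equation}
Two consequences of our main result can be stated at once.

\begin{theorem}\label{ThWell}
Let $2\le N\le7$ and $k=N-1$. Let $\Omega_0,\Omega_1$ be nonempty smooth bounded open sets with $\overline{\Omega_0}\subset\Omega_1$, and let $V$ be smooth and positive near $\overline{\Omega_1}\setminus\Omega_0$. Denote by $\nu$ their outer unit normals and by $\operatorname{div}\nu$ the sum of the principal curvatures. Assume that
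\begin{equation}\label{well}
 \operatorname{div}\nu+\sigma\frac{\partial_\nu V}V<0\ \text{ on }\partial\Omega_0,\qquad
 \operatorname{div}\nu+\sigma\frac{\partial_\nu V}V>0\ \text{ on }\partial\Omega_1.
\end{equation}
Then, for $\e$ in a set of density one, \eqref{NLS} has a solution $u_\e$ concentrating on a closed hypersurface $\Sigma_\e\subset\Omega_1\setminus\overline{\Omega_0}$. Along subsequences, $\Sigma_\e$ converges smoothly to a component of $\partial E$, where $E$ minimizes $\M(\partial E)$ among the sets such that $\Omega_0\subset E\subset\Omega_1$.
\end{theorem}

For a radial potential and concentric balls, \eqref{well} says that $r^{N-1}V(r)^\sigma$ has a negative derivative at the inner radius and a positive one at the outer radius. Theorem~\ref{ThWell} is thus a nonsymmetric counterpart of \cite[Theorem 2]{BDVS}. The minimizers need not be isolated, and there is no upper bound on $p$.

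\begin{theorem}\label{ThMin}
Let $1\le k\le N-1$, and let $\Gamma$ be a closed $k$-dimensional submanifold near which $V$ is smooth and positive. Assume that $\M(\Gamma')>\M(\Gamma)$ for every $\Gamma'\ne\Gamma$ close to $\Gamma$ in the smooth topology. Assume also that $V$ is real-analytic near $\Gamma$, or that $\Gamma$ is a connected hypersurface. Then, for $\e$ in a set of density one, \eqref{NLS} has a solution $u_\e$ concentrating on a submanifold $\Sigma_\e$, and $\Sigma_\e\to\Gamma$ smoothly.
\end{theorem}

Both statements follow from Theorem~\ref{ThMain} below, which also covers degenerate saddle points of odd index and contains Theorem~\ref{ThMSY}.

The difficulty lies in the interaction between degeneracy and resonance. As $\e$ varies, eigenvalues of the linearized equation keep crossing zero. In the nondegenerate case one discards the corresponding values of $\e$. In the degenerate case the position $t$ of the submanifold is a further unknown and the resonant values move with $t$, so one cannot expect any $\e$ to be nonresonant for all $t$. We therefore keep the resonant modes $z$ as unknowns. The principal part of the reduced energy is
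\[
 \Phi(t)+\tfrac12\ip{Q(t)z}z .
\]
It is even in $z$, so the degree of its gradient has the same parity as that of $\nabla\Phi$, however the eigenvalues of $Q(t)$ cross zero. The main task is to find a domain on whose boundary this gradient dominates the neglected terms. We do so with a quantitative Sard lemma whose constants are only polynomial in the dimension of $z$. This is essential, because that dimension grows like a power of $1/\e$.

Several ingredients are borrowed. Expansions to arbitrary order and the monotonicity of the resonant eigenvalues in $\e$ come from \cite{MaMo,MaMa}; see also \cite{MSY}. The penalization and the barriers follow \cite{DF,BVS,MVS,BDVS}. The elimination of high modes is the reduction of \cite{AZ}. The use of polynomial approximation to measure near-critical values is due to Yomdin \cite{Yom}.

\section{Assumptions and main result}

\subsection{The potential}
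We denote by $\mathcal O$ an open set on which $V$ is smooth and positive. All submanifolds are smooth, closed, embedded in $\mathcal O$ and of dimension $k$. We fix $\theta>\frac2{p-1}$, and we require $\theta<N-2$ when the first alternative in \eqref{G} is used.

\subsection{The limit equation}
We have $w_a(\xi)=a^{1/(p-1)}w_1(\sqrt a\,\xi)$. The operator $-\Delta+a-pw_a^{p-1}$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1w_a,\dots,\partial_nw_a$ \cite{Kw,NT}. Moreover, $w_a$ decays exponentially, $w_a'/w_a\to-\sqrt a$ at infinity, and each derivative of $w_a$ is $O(w_a)$. Let $\mathcal E:=\int(\partial_1w_1)^2$. By scaling and the Pohozaev identity, the energy of $w_a$ is $\mathcal Ea^\sigma$, and
\begin{equation}\label{Poh}
 \int_{\R^n}\partial_iw_a\,\partial_jw_a=\mathcal Ea^\sigma\delta_{ij},\qquad\int_{\R^n}w_a^2=2\sigma\mathcal Ea^{\sigma-1}.
\end{equation}

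\subsection{The weighted volume}\label{sec:adm}
For vector fields along $\Sigma$, set $\ip\beta{\beta'}:=\int_\Sigma V^\sigma\beta\cdot\beta'$. The first variation of $\M$ is $\ip{\h}{\cdot\,}$, where
\[
 \h:=\sigma V^{-1}\nabla^\perp V-H
\]
and $H$ is the mean curvature vector. If $\h=0$, we call $\Sigma$ \emph{stationary}. The linearization of $\h$ on normal fields is then the \emph{Jacobi operator} $\J$, which is elliptic and self-adjoint.

Let $D\subset\R^m$ be a closed ball, $m\ge0$. Let $(\iota_t)_{t\in D}$ be a smooth family of embeddings of a closed manifold, with images $\Gamma_t$. We call the family \emph{admissible} if there are normal fields $Y_1,\dots,Y_m$ along $\Gamma_t$, smooth in $t$, such that
\begin{itemize}
\item[$(A_1)$] $\ip{Y_i}{\partial_{t_j}\iota_t}=\delta_{ij}$ and $\h\in\operatorname{span}\{Y_i\}$ on every $\Gamma_t$;
\item[$(A_2)$] whenever $\Gamma_t$ is stationary, the operator
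\begin{equation}\label{aug}
 (\beta,a)\mapsto\Bigl(\J\beta-\sum_ia_iY_i,\ \bigl(\ip\beta{Y_i}\bigr)_i\Bigr),
\end{equation}
acting on normal fields $\beta$ and $a\in\R^m$, is injective.
\end{itemize}
The operator \eqref{aug} has Fredholm index zero, so it is then invertible. The \emph{reduced volume} is $A(t):=\M(\Gamma_t)$. By $(A_1)$, $\h=\sum_i\partial_iA(t)\,Y_i$.

Every stationary $\Gamma$ belongs to an admissible family with $m=\dim\ker\J$, given by the usual Lyapunov--Schmidt reduction. Indeed, let $(Y_i^0)$ be an orthonormal basis of $\ker\J$. For small $t$, there is a unique small normal field $b_t\perp\ker\J$ such that $\iota_t=\mathrm{id}+\sum t_iY_i^0+b_t$ is critical for $\M$ under variations orthogonal to $\ker\J$. Define $Y_i$ by $\ip{Y_i}\beta_{\Gamma_t}=\ip{Y_i^0}\beta_\Gamma$ for all fields $\beta$ normal to $\Gamma$. Then $(A_1)$ holds, and $(A_2)$ holds by continuity from $t=0$. If $\Gamma$ is an isolated stationary submanifold, its \emph{index} is the Brouwer degree of $\nabla A$ on a small ball. It equals $1$ by convention when $m=0$.

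\begin{theorem}\label{ThMain}
Let $(\Gamma_t)_{t\in D}$ be an admissible family such that $\nabla A\ne0$ on $\partial D$ and $\deg(\nabla A,D,0)$ is odd. Assume one of the following:
\begin{enumerate}[\rm(a)]
\item $m\le1$;
\item $D$ is centred at $0$, and $\abs{\nabla A(t)}\ge c\abs t^q$ on $D$ for some $c,q>0$.
\end{enumerate}
Then, for $\e$ in a set of density one, there exist $t_\e\in D$, a submanifold $\Sigma_\e$ and a solution $u_\e$ of \eqref{NLS} with the following properties. We have $\nabla A(t_\e)\to0$, the distance from $\Sigma_\e$ to $\Gamma_{t_\e}$ is $O(\e)$ in every $C^l$ norm, and $u_\e$ concentrates on $\Sigma_\e$. Moreover, $\nabla u_\e\in L^2(\R^N)$, and $u_\e(x)\le C\e(1+\abs x)^{-\theta}$ outside a fixed compact set.
\end{theorem}

If $N\ge5$, or if the second alternative in \eqref{G} holds, we can take $\theta>N/2$, and then $u_\e\in H^1(\R^N)$.

If $V$ is real-analytic near $\Gamma$, the reduction above is analytic in H\"older spaces, so $A$ is analytic (see \cite{Sim}). By the {\L}ojasiewicz inequality \cite{BM}, condition (b) then holds on a small ball as soon as $0$ is an isolated critical point. Hence, \emph{for an analytic potential, every isolated stationary submanifold of odd index is a concentration set}.

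We make no claim about the remaining values of $\e$, about even indices, or about smooth potentials for which both (a) and (b) fail.

\subsection{The particular cases}
We shall use a diagonal argument. If the sets $\mathcal S_j$ have density one and $r_j\to0$ fast enough, then $\bigcup_j\mathcal S_j\cap(r_{j+1},r_j]$ has density one.

\begin{proof}[Proof of Theorem~\ref{ThMin}]
The reduced volume has a strict local minimum at $0$. If $V$ is analytic, the {\L}ojasiewicz gradient inequality shows that all critical points near $0$ have the value $A(0)$. Thus $0$ is an isolated critical point. Its index is $1$ by \cite{Rab}, and case (b) applies.

If $\Gamma$ is a connected hypersurface, then $\J\ge0$ is a scalar operator with a simple first eigenvalue, so $m\le1$. If $m=1$, there are arbitrarily small intervals around $0$ with $A'<0$ at the left end and $A'>0$ at the right end. We apply case (a) on each of them and use the diagonal argument.
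\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThWell}]
The functional $\M(\partial E)$ is the perimeter for a conformal metric, so it has minimizers under the constraint $\Omega_0\subset E\subset\Omega_1$. The inequalities \eqref{well} persist on parallel hypersurfaces in collars of $\partial\Omega_0$ and $\partial\Omega_1$. The divergence theorem, applied to $V^\sigma\nu$, shows that the boundary of a minimizer avoids these collars. Since $N\le7$, the boundaries of the minimizers are smooth and form a compact set for smooth convergence with multiplicity one \cite[Chapter 7]{SimB}.

Fix a minimizer $E_0$ and a component $\Gamma$ of $\partial E_0$. Let $\mathcal K$ be the compact set of connected hypersurfaces that can replace $\Gamma$ in $\partial E_0$ so as to bound another minimizer. On each of them $\J\ge0$, and $\ker\J$ is trivial or is spanned by a positive multiple of $\nu$. Take $Y_1=V^{-\sigma}\nu$. If $\J\beta=aY_1$ and $\ip\beta{Y_1}=0$, then $\ip{\J\beta}\beta=0$. So $\beta\in\ker\J$, whence $\beta=0$ and $a=0$. Thus \eqref{aug} is invertible.

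By the implicit function theorem, the hypersurfaces near $\mathcal K$ on which $\h$ is a constant multiple of $Y_1$ form a one-dimensional manifold. The enclosed volume $t$ is a local coordinate on it. The component of $\Gamma$ in $\mathcal K$ is therefore an arc $(\Gamma_t)_{t_1\le t\le t_2}$, possibly reduced to a point. This arc extends to an admissible family on a slightly larger interval.

We have $A(t)\ge\M(\Gamma)$, with equality exactly when $\Gamma_t\in\mathcal K$. By maximality of the arc, there are points $t<t_1$ with $A'(t)<0$ and points $t>t_2$ with $A'(t)>0$, arbitrarily close to $[t_1,t_2]$. Case (a) and the diagonal argument give the result.
\end{proof}

It remains to prove Theorem~\ref{ThMain}. Section~\ref{sec:pen} introduces a penalized equation, and Section~\ref{sec:app} provides approximate solutions. In Section~\ref{sec:red} the problem is reduced to finite dimension, and in Section~\ref{sec:res} the reduced problem is solved. Section~\ref{sec:bar} removes the penalization.

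\section{The penalization scheme}\label{sec:pen}

We write
\[
 \e=s\e_0,\qquad s\in[1,2],
\]
and we let $\e_0\to0$. It suffices to find solutions for all $s$ outside a set of measure $o(1)$, since we can then take $\e_0=2^{-j}$. Constants never depend on $\e_0$, $s$ or $t$.

\begin{lemma}\label{LemW}
There are $c>0$ and a smooth positive function $W$, comparable to $(1+\abs x)^{-\theta}$, such that $\abs{\nabla W}\le CW/(1+\abs x)$ and, for small $\e$,
\[
 -\e^2\Delta W+VW\ge c\,\e^2(1+\abs x)^{-2}W\qquad\text{in }\R^N.
\]
\end{lemma}
\begin{proof}
If $\theta<N-2$, take $W=(1+\abs x^2)^{-\theta/2}$. Then $-\Delta W\ge\theta(N-2-\theta)(1+\abs x^2)^{-1}W$. Otherwise, $V\ge c\abs x^{-2}$ outside some ball $B_r$. Take $W=r^2+1-\abs x^2$ in $B_r$, and extend it to a smooth positive function equal to $\abs x^{-\theta}$ near infinity. In $B_r$ we have $-\Delta W=2N$. Outside $B_r$ we have $\abs{\Delta W}\le CVW$.
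\end{proof}

Let $\mathcal H$ be the completion of $C_c^\infty(\R^N)$ for the norm
\[
 \norm\varphi^2:=\e_0^{-n}\int_{\R^N}\e_0^2\abs{\nabla\varphi}^2+V\varphi^2.
\]
Multiplying the inequality of Lemma~\ref{LemW} by $\varphi^2/W$, we obtain
\begin{equation}\label{Hardy}
 \e_0^{2-n}\int_{\R^N}\frac{\varphi^2}{(1+\abs x)^2}\le C\norm\varphi^2.
\end{equation}
By truncation, $\mathcal H$ consists of the functions in $H^1_{\rm loc}$ for which both sides of \eqref{Hardy} are finite. Fix $\gamma>0$ such that $\gamma\le\min\{1,p-1\}$, $(N-2)\gamma\le4$ and $\theta(p-1-\gamma)\ge2$. The Sobolev inequality on dyadic annuli and \eqref{Hardy} give
\begin{equation}\label{Sob}
 \e_0^{-n}\int_{\R^N}\frac{\abs\varphi^{2+\gamma}}{(1+\abs x)^2}\le C\e_0^{-3}\norm\varphi^{2+\gamma}.
\end{equation}

Choose a bounded open set $\Lambda$ containing all the $\Gamma_t$, with $\overline\Lambda\subset\mathcal O$. Set $\Theta_0:=4\sup_{x\in\Lambda}w_{V(x)}(0)$ and
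\[
 g(x,u):=\min\{u_+,\Theta(x)\}^p,\qquad
 \Theta(x):=\begin{cases}\Theta_0&\text{if }x\in\Lambda,\\ \e_0^{3/(p-1)}W(x)&\text{if }x\notin\Lambda.\end{cases}
\]
The function $g$ is nondecreasing and Lipschitz in $u$, with
\begin{equation}\label{Lip}
 \partial_ug\le C\ \text{ in }\Lambda,\qquad\partial_ug\le C\e_0^3(1+\abs x)^{-2}\ \text{ outside }\Lambda.
\end{equation}
Let $G(x,u):=\int_0^ug(x,v)\,dv$. The penalized equation
\begin{equation}\label{Pe}\tag{$\mathcal P_\e$}
 -\e^2\Delta u+Vu=g(x,u)
\end{equation}
is the Euler--Lagrange equation of the $C^1$ functional
\[
 I_\e(u):=\int_{\R^N}\tfrac12\bigl(\e^2\abs{\nabla u}^2+Vu^2\bigr)-G(x,u),\qquad u\in\mathcal H.
\]

\begin{lemma}\label{LemTaylor}
Let $0\le U\le\Theta_0/2$, with $U=0$ if $x\notin\Lambda$, and set
\[
 \mathcal T:=G(x,U+\varphi)-G(x,U)-U^p\varphi-\tfrac p2U^{p-1}\varphi^2.
\]
Then, for every $\varphi\in\R$,
\[
 \abs{\partial_\varphi\mathcal T}\le\frac{C\abs\varphi^{1+\gamma}}{(1+\abs x)^2},\qquad
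 \abs{\mathcal T}+\abs{U\partial_U\mathcal T}\le\frac{C\abs\varphi^{2+\gamma}}{(1+\abs x)^2},
\]
where $U\partial_U\mathcal T$ is taken to be $0$ if $U=0$.
\end{lemma}
\begin{proof}
Outside $\Lambda$, use $g\le\Theta^{p-1-\gamma}\abs\varphi^{1+\gamma}$. In $\Lambda$, the function $g$ is Lipschitz on $\R$ and of class $C^{1,\gamma}$ on $[-\Theta_0,\Theta_0]$. This gives the bounds on $\partial_\varphi\mathcal T$ and $\mathcal T$. If $\abs\varphi\le U/2$, Taylor's formula gives $\abs{U\partial_U\mathcal T}\le CU^{p-2}\abs\varphi^3\le C\abs\varphi^{2+\gamma}$. If $\abs\varphi>U/2$, each term of $U\partial_U\mathcal T$ is at most $C\min\{\abs\varphi^{p+1},\varphi^2\}\le C\abs\varphi^{2+\gamma}$.
\end{proof}

\section{Approximate solutions}\label{sec:app}

We fix a large integer $M$, to be specified in \eqref{param}. Constants may depend on $M$.

\subsection{The profile along a submanifold}
Near a submanifold $\Sigma$, write $x=y+\e\xi$ with $y\in\Sigma$ and $\xi\in N_y\Sigma$. Let $S_\xi$ be the shape operator, so that $\operatorname{tr}S_\xi=H\cdot\xi$. Let $\nabla^h$ be the horizontal gradient for the normal connection. Then
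\begin{equation}\label{Fermi}
\begin{aligned}
 dx&=\e^n\det(I-\e S_\xi)\,d\xi\,dy,\\
 \e^2\abs{\nabla u}^2&=\abs{\nabla_\xi u}^2+\e^2\abs{(I-\e S_\xi)^{-1}\nabla^hu}^2.
\end{aligned}
\end{equation}
Hence $\e^2\Delta=\Delta_\xi-\e H\cdot\nabla_\xi+O(\e^2)$. The coefficients of this expansion are polynomial in $\xi$, and horizontal derivatives first appear at order $\e^2$. The expansion is invariant under $(\e,\xi)\mapsto(-\e,-\xi)$.

We abbreviate $w=w_{V(y)}(\xi)$, $\nabla w=\nabla_\xi w$ and $L_0=-\Delta_\xi+V(y)-pw^{p-1}$. Let $\mathcal W$ be the space of smooth functions on the normal bundle each of whose derivatives is bounded by $w$ times a polynomial in $\abs\xi$. When $\Sigma$ depends smoothly on parameters, we include the derivatives with respect to them.

On the orthogonal complement of its kernel, $L_0^{-1}$ preserves $\mathcal W$. Indeed, for $d\ge1$ and large $\abs\xi$ we have $L_0(\abs\xi^dw)\ge c\abs\xi^{d-1}w$. The claim follows from the maximum principle, local elliptic estimates, and differentiation of the equation.

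Set $R:=(\log\e_0)^2$ and $\chi:=\chi_0(\abs\xi/R)$, where $\chi_0$ is a smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In the region $\abs\xi\le2R$, we write $O_{\mathcal W}(\e^j)$ for $\e^j$ times a function that satisfies the bounds defining $\mathcal W$ uniformly.

\begin{lemma}\label{LemProfile}
There are functions $U_j\in\mathcal W$ of parity $(-1)^j$ in $\xi$ and normal fields $\h_j$, depending smoothly on finitely many derivatives of $\Sigma$, with the following properties. We have $U_0=w$, $\h_0=\h$ and $\h_1=0$. The sums $\tilde U=\sum_{j\le M}\e^jU_j$ and $\h^\e=\sum_{j<M}\e^j\h_j$ satisfy
\begin{equation}\label{resid}
 -\e^2\Delta\tilde U+V\tilde U-\tilde U^p=-\e\,\h^\e\cdot\nabla w+O_{\mathcal W}(\e^{M+1}).
\end{equation}
\end{lemma}
\begin{proof}
For any $U_j\in\mathcal W$, we have $\tilde U/w\to1$ uniformly on $\abs\xi\le2R$. We can thus expand $\tilde U^p=w^p(\tilde U/w)^p$ in powers of $\e$, with coefficients in $\mathcal W$. The equation at order $\e^j$ is
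\[
 L_0U_j=F_j-\h_{j-1}\cdot\nabla w,
\]
where $F_j\in\mathcal W$ is determined by $U_0,\dots,U_{j-1}$ and has parity $(-1)^j$. We choose $\h_{j-1}$ so that the right-hand side is orthogonal to $\ker L_0$, and we take $U_j\perp\ker L_0$. For even $j$, parity gives $\h_{j-1}=0$. Finally, $F_1=-H\cdot\nabla w-(\nabla V\cdot\xi)w$, so \eqref{Poh} gives $\h_0=\h$.
\end{proof}

We set
\[
 U:=\chi\tilde U,\qquad L:=-\e^2\Delta+V-pU^{p-1},\qquad(\zeta,\psi):=\e^{-n}\int_{\R^N}\zeta\psi.
\]
All errors caused by the cut-off are $O(\e^j)$ for every $j$, because $w$ decays exponentially.

The next lemma gives the action of $L$ on the modes that displace $\Sigma$.

\begin{lemma}\label{LemTest}
There are a second-order operator $\J_\Sigma$ on normal fields, depending smoothly on $\Sigma$, and a linear map $\beta\mapsto T\beta$ into functions supported in $\abs\xi\le2R$, such that
\[
 T\beta=\chi\,\beta\cdot\nabla w+f_1,\qquad LT\beta=\e^2\chi\,(\J_\Sigma\beta)\cdot\nabla w+f_2,
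\]
where
\begin{gather*}
 (f_1,f_1)^{1/2}\le C\e\norm\beta_{H^2},\qquad(f_2,f_2)^{1/2}\le C\e^3\norm\beta_{H^2}+C\e^4\norm\beta_{H^4},\\
 \norm{T\beta}\le C\norm\beta_{H^2}+C\e^3\norm\beta_{H^3}.
\end{gather*}
If $\Sigma$ is stationary, then $\J_\Sigma$ is its Jacobi operator.
\end{lemma}
\begin{proof}
Expand $-\e^2\Delta+V-p\tilde U^{p-1}=L_0+\e L_1+\e^2L_2+\e^3L_{3,\e}$. The operator $L_1$ contains no horizontal derivative and reverses parity. The operators $L_2$ and $L_{3,\e}$ have order at most two, with coefficients of polynomial growth in $\xi$.

Let $T_0\beta=\beta\cdot\nabla w$. The function $L_1T_0\beta$ is even, hence orthogonal to $\ker L_0$, and we set $T_1\beta=-L_0^{-1}L_1T_0\beta$. We then define $\J_\Sigma\beta$ and $T_2\beta\perp\ker L_0$ by
\begin{equation}\label{defJ}
 L_0T_2\beta+L_1T_1\beta+L_2T_0\beta=(\J_\Sigma\beta)\cdot\nabla w.
\end{equation}
The operators $T_0,T_1$ have order $0$ in $\beta$, and $T_2,\J_\Sigma$ have order at most $2$. The estimates follow for $T=\chi(T_0+\e T_1+\e^2T_2)$.

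Assume now that $\Sigma$ is stationary, and let $\beta$ be smooth. Apply Lemma~\ref{LemProfile} to $\Sigma_\tau=\{y+\tau\beta(y)\}$, and apply $-\e\partial_\tau$ to \eqref{resid} at $\tau=0$, with $x$ fixed. We have $-\e\partial_\tau\tilde U=T_0\beta+\e T_1'+\e^2T_2'+\cdots$ for some $T_j'\in\mathcal W$. Since $\h^\e=O(\e^2)$ on $\Sigma$, we obtain
\[
 (L_0+\e L_1+\e^2L_2)(T_0\beta+\e T_1'+\e^2T_2')=\e^2(\J\beta)\cdot\nabla w+O_{\mathcal W}(\e^3).
\]
At order $\e$, this gives $T_1'-T_1\beta\in\ker L_0$, so that $L_1(T_1'-T_1\beta)$ is even. Projecting the terms of order $\e^2$ on $\ker L_0$ and comparing with \eqref{defJ}, we get $\J_\Sigma\beta=\J\beta$.
\end{proof}

\subsection{The choice of the submanifolds}

\begin{lemma}\label{LemSigma}
After replacing $D$ by a smaller ball on which the hypotheses of Theorem~\ref{ThMain} still hold, there are embeddings $\iota_{t,\e}$ with images $\Sigma_{t,\e}$, normal fields $Y_i$ along $\Sigma_{t,\e}$ and coefficients $a_i(t,\e)$ with the following properties. They are smooth in $(t,\e)$ up to $\e=0$, they reduce to $\iota_t$, $Y_i$ and $\partial_iA(t)$ at $\e=0$, and
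\[
 \h^\e=\sum_ia_iY_i+O(\e^M)\qquad\text{on }\Sigma_{t,\e},
\]
together with all derivatives in $y$ and $t$.
\end{lemma}
\begin{proof}
We look for $\iota_{t,\e}=\iota_t+b$, where $b$ is normal to $\Gamma_t$ and $\ip b{Y_i}=0$ for all $i$. On the new submanifold, we replace $Y_i$ by its normal component, and we project the equation $\h^\e=\sum a_iY_i$ pointwise on $N\Gamma_t$. For $\e=0$, this system has the solution $(b,a)=(0,\nabla A(t))$.

The linearization at this solution is an elliptic system that depends smoothly on $t$. It coincides with \eqref{aug} when $\nabla A(t)=0$, so it is invertible for $t$ near the critical set of $A$. In case (b), we replace $D$ by a small ball. If $m=1$, we cover the critical set by finitely many disjoint intervals on which invertibility holds, and we keep one on which the degree is odd. The Taylor coefficients of $(b,a)$ in $\e$ are now determined recursively, and they are smooth in $t$. We truncate the series at order $M-1$.
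\end{proof}

Let $\omega=(t,s)$ range over $\Pi:=D\times[1,2]$. From now on $U$, $L$, $T$ and the coordinates $(y,\xi)$ refer to $\Sigma_{t,\e}$.

Let $\Gamma$ be the member of the family at the centre of $D$, and use it as the domain of the embeddings. Since the parameter set is convex, there are smooth families of isometries $O_{t,\e}(y):N_y\Gamma\to N_{\iota_{t,\e}(y)}\Sigma_{t,\e}$. By the isotopy extension theorem, there are diffeomorphisms $\Psi$ of $\R^N$, smooth in $(t,s,\e)$ and equal to the identity outside a fixed compact subset of $\Lambda$, such that
\begin{equation}\label{Psi}
 \Psi(y+v)=\iota_{t,\e}(y)+s\,O_{t,\e}(y)v
\end{equation}
for $v\in N_y\Gamma$ of length at most a fixed small constant. We take $\e=s\e_0$ in $\Psi$.

The norms $\norm\varphi$ and $\norm{\varphi\circ\Psi^{-1}}$ are uniformly equivalent. If $v=\e_0\xi$, then \eqref{Psi} maps $y+v$ to the point with scaled normal coordinate $O_{t,\e}\xi$. Consequently, each $\omega$-derivative of $U\circ\Psi$ is bounded by $U\circ\Psi$ times a polynomial in $\abs\xi$. The same is true of $U^{p-1}\circ\Psi$.

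\section{The reduced problem}\label{sec:red}

\subsection{The extended functional}
Let $\ell=(\ell_1,\dots,\ell_m)$ be given by $\ell_i(\zeta):=(\chi\,Y_i\cdot\nabla w,\zeta)$. For $z=(\varphi,\lambda)$ in $\mathcal Z:=\mathcal H\times\R^m$, we write $\zeta=\varphi\circ\Psi^{-1}$ and set
\[
 \F(\omega,z):=\e^{-n}I_\e(U+\zeta)+(\e a+\lambda)\cdot\ell(\zeta).
\]
After the change of variables $\Psi$, we see that $\F$ is of class $C^1$ in $(t,z)$. Define a self-adjoint operator $\Q=\Q(\omega)$ on $\mathcal Z$ by
\[
 \ip{\Q z}z:=(L\zeta,\zeta)+2\lambda\cdot\ell(\zeta).
\]
By the last paragraph of Section~\ref{sec:app}, $\Q$ and each of its $\omega$-derivatives are uniformly bounded.

By \eqref{Fermi}, the energy $\e^{-n}I_\e(U)$ has an expansion in powers of $\e$ with smooth coefficients. We denote its truncation by
\begin{equation}\label{Phi}
 \Phi(t,s):=\sum_{j=0}^M(s\e_0)^j\Phi_j(t),\qquad\Phi_0=\mathcal EA.
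\end{equation}

\begin{lemma}\label{LemExp}
The remainder $\mathcal R:=\F-\Phi-\frac12\ip{\Q z}z$ satisfies, for $\norm z\le1$,
\[
 \norm{\nabla_z\mathcal R}\le C\bigl(\e_0^M+\e_0^{-4}\norm z^{1+\gamma}\bigr),\qquad
 \abs{\nabla_t\mathcal R}\le C\bigl(\e_0^M+\e_0^{-4}\norm z^{2+\gamma}\bigr).
\]
\end{lemma}
\begin{proof}
We have
\[
 \mathcal R=\bigl[\e^{-n}I_\e(U)-\Phi\bigr]+\bigl[\e^{-n}I_\e'(U)\zeta+\e a\cdot\ell(\zeta)\bigr]-\e^{-n}\int_{\R^N}\mathcal T(x,U,\zeta)\,dx.
\]
The first bracket and its $t$-derivatives are $O(\e^M)$. By Lemmas~\ref{LemProfile} and~\ref{LemSigma}, the second bracket is a linear form in $\varphi$ which, like its $t$-derivatives, has norm $O(\e^M)$. In the last integral we change variables by $\Psi$. It then depends on $t$ only through the Jacobian and through $U\circ\Psi$, and $\abs{\nabla_t(U\circ\Psi)}\le\e_0^{-1}U\circ\Psi$. We conclude by Lemma~\ref{LemTaylor}, H\"older's inequality and \eqref{Sob}.
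\end{proof}

\subsection{Monotonicity on the approximate kernel}

\begin{proposition}\label{PropMono}
There is $c>0$ such that, for small $\e_0$, the conditions $\abs{\nabla_t\Phi(\omega)}\le\e_0$ and $\norm{\Q z}\le\e_0^3\norm z$ imply
\[
 \ip{\partial_s\Q\,z}z\ge c\norm z^2.
\]
\end{proposition}
\begin{proof}
Otherwise there is a sequence with $\e_0\to0$, $\norm z=1$ and $\limsup\ip{\partial_s\Q\,z}z\le0$ along which both conditions hold. We may assume that $t\to t_*$. Then $\nabla A(t_*)=0$, and $\Sigma=\Sigma_{t,\e}$ converges smoothly to the stationary submanifold $\Gamma_{t_*}$. The second condition reads
\begin{equation}\label{ker}
 (L\zeta,\psi)+\lambda\cdot\ell(\psi)=O(\e^3)\norm\psi\quad\text{for all }\psi\in\mathcal H,\qquad\ell(\zeta)=O(\e^3).
\end{equation}

\emph{Step 1: localization.} By Lemma~\ref{LemTest} and \eqref{Poh},
\begin{equation}\label{lT}
 \ell_i(T\beta)=\mathcal E\ip{Y_i}\beta+O(\e)\norm\beta_{H^2}.
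\end{equation}
Taking $\psi=TY_j$ in \eqref{ker} gives $\lambda=O(\e^2)$. Next take $\psi=(1-\chi)^2\zeta$. We have $\e\abs{\nabla\chi}\le C/R$, and $U^{p-1}\to0$ uniformly on the support of $1-\chi$. Both functions are supported in $\Lambda$, where $V\ge c$. Hence $\norm{(1-\chi)\zeta}\to0$. Thus $\zeta_0:=\chi\zeta$ satisfies $\norm{\zeta_0}\ge c$, and $(L\zeta_0,\psi)=o(1)\norm\psi$ for all $\psi$.

\emph{Step 2: the derivative in $s$.} Since $\partial_s\Q$ is bounded, we may replace $z$ by $(\zeta_0\circ\Psi,0)$ in $\ip{\partial_s\Q\,z}z$, up to $o(1)$. Express $(L\zeta_0,\zeta_0)$ by \eqref{Fermi} and pull it back by \eqref{Psi}. Its coefficients then depend on $s$ only through $\e$, and $\partial_s=\e_0\partial_\e$. On $\abs\xi\le2R$, this derivative produces terms of size $\e$ times a power of $R$, except when it falls on the factor $\e^2$ of the horizontal gradient. Therefore
\[
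 \ip{\partial_s\Q\,z}z=\frac2s\int_{N\Sigma}\abs{\e\nabla^h\zeta_0}^2\,d\xi\,dy+o(1).
\]
It follows that $\e\nabla^h\zeta_0\to0$ in $L^2(N\Sigma)$.

\emph{Step 3: only the displacement modes survive.} In each fibre, decompose
\[
 \zeta_0=\zeta^-+b(y)\cdot\nabla w+\zeta^+
\]
along the negative, null and positive spectral subspaces of $L_0$. The first two projections have finite rank and depend smoothly on $y$. Hence $\e\nabla b$ and $\e\nabla^h\zeta^\pm$ tend to $0$ in $L^2$.

Take $\psi=\chi_0(\abs\xi/2R)(\zeta^+-\zeta^-)$, which is bounded in $\mathcal H$ and equals $\zeta^+-\zeta^-$ on the support of $\zeta_0$. Then
\[
 o(1)=(L\zeta_0,\psi)=\int_{N\Sigma}(L_0\zeta_0)(\zeta^+-\zeta^-)+o(1).
\]
By the spectral gap of $L_0$, the functions $\zeta^\pm$ and $\nabla_\xi\zeta^\pm$ tend to $0$ in $L^2$. Hence $c\le\norm b_{L^2}\le C$. Since $\ell(\zeta)\to0$, we also have $\ip b{Y_i}\to0$.

\emph{Step 4: contradiction with $(A_2)$.} Let $\eta:=\e+\e\norm{\nabla b}_{L^2}$, so that $\eta\to0$. Let $b':=(1+\e^2\eta^{-1}\nabla^*\nabla)^{-1}b$. Then
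\[
 \norm{b-b'}_{L^2}\le C\sqrt\eta,\qquad\e^2\norm{b'}_{H^2}\le C\eta.
\]
The coefficients of $\J_\Sigma$ converge smoothly to those of the Jacobi operator of $\Gamma_{t_*}$. By $(A_2)$, we can solve
\[
 \J_\Sigma\beta=b'+\sum_ia_i'Y_i,\qquad\ip\beta{Y_i}=0,
\]
with $\norm\beta_{H^2}+\abs{a'}\le C$ and $\e^2\norm\beta_{H^4}\le C\eta$. Then $\norm{T\beta}\le C$, and $\lambda\cdot\ell(T\beta)=O(\e^3)$ by \eqref{lT}. Taking $\psi=T\beta$ in \eqref{ker} and using Lemma~\ref{LemTest}, we find
\[
 O(\e^3)=(\zeta,LT\beta)=\e^2\Bigl(\mathcal E\Bigl\langle b,\,b'+\sum_ia_i'Y_i\Bigr\rangle+o(1)\Bigr)=\e^2\bigl(\mathcal E\ip bb+o(1)\bigr).
\]
This contradicts $\norm b_{L^2}\ge c$.
\end{proof}

\subsection{Elimination of the high modes}
Cover $\overline\Lambda$ by $O(\e_0^{-N})$ cubes of a grid of side $c_0\e_0$. Let $\mathcal Z_2$ be the space of pairs $(\varphi,0)\in\mathcal Z$ such that $\varphi$ has mean zero on each cube. Let $\mathcal Z_1:=\mathcal Z_2^\perp$, so that
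\[
 \dim\mathcal Z_1\le C\e_0^{-N}.
\]
We denote the norm of $\mathcal Z_1$ by $\abs{\,\cdot\,}$.

On $\mathcal Z_2$, Poincar\'e's inequality gives $\e_0^{-n}\int_\Lambda\varphi^2\le Cc_0^2\norm\varphi^2$. Fix $c_0$ small. By \eqref{Lip} and \eqref{Hardy}, $\F$ is then uniformly strongly convex in the directions of $\mathcal Z_2$, and $\Q$ is uniformly positive on $\mathcal Z_2$.

For $z\in\mathcal Z_1$, there is thus a unique $\hat z\in z+\mathcal Z_2$ such that $\nabla_z\F(\omega,\hat z)\in\mathcal Z_1$, and it depends continuously on $(t,z)$. Likewise, there is a unique $\mathsf Pz\in z+\mathcal Z_2$ such that
\[
 Qz:=\Q\mathsf Pz\in\mathcal Z_1.
\]
The operator $Q=Q(\omega)$ on $\mathcal Z_1$ is the Schur complement of $\Q$. It is symmetric, and each of its $\omega$-derivatives is uniformly bounded. Moreover,
\[
 \abs z\le\norm{\mathsf Pz}\le C\abs z,\qquad\ip{\partial_\omega Q\,z}z=\ip{\partial_\omega\Q\,\mathsf Pz}{\mathsf Pz}.
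\]
Proposition~\ref{PropMono} therefore gives
\begin{equation}\label{mono}
 \abs{\nabla_t\Phi}\le\e_0\ \text{ and }\ \abs{Qz}\le\e_0^3\abs z\quad\Longrightarrow\quad\ip{\partial_sQ\,z}z\ge c\abs z^2.
\end{equation}

For fixed $s$, consider the two continuous vector fields on $D\times\mathcal Z_1$ given by
\begin{align*}
 X(t,z)&:=\bigl(\nabla_t\F(\omega,\hat z),\ \nabla_z\F(\omega,\hat z)\bigr),\\
 X_0(t,z)&:=\bigl(\nabla_t\Phi+\tfrac12\ip{\nabla_tQ\,z}z,\ Qz\bigr).
\end{align*}
Strong convexity and Lemma~\ref{LemExp} give $\norm{\hat z-\mathsf Pz}\le C(\e_0^M+\e_0^{-4}\abs z^{1+\gamma})$. Hence, as long as $\abs z^\gamma\le\e_0^4$, we have $\norm{\hat z}\le C(\abs z+\e_0^M)$ and
\begin{equation}\label{XX0}
 X-X_0=\Bigl(O\bigl(\e_0^M+\e_0^{-4}\abs z^{2+\gamma}\bigr),\ O\bigl(\e_0^M+\e_0^{-4}\abs z^{1+\gamma}\bigr)\Bigr).
\end{equation}

\section{Resonances}\label{sec:res}

\subsection{A quantitative Sard lemma}
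In the next lemma, $\Phi$ is any continuous function on $\Pi$. We write $v=(v_t,v_s)\in\R^m\times\R$, and $\partial_v$ is the derivative in the direction $v$.

\begin{lemma}\label{LemSard}
There is an exponent $C_*$, depending only on $m$, with the following property. Let $P\ge2$ be an integer and let $\eta,\rho>0$. Let $Z\subset\Pi\times\R$ be bounded and be the union of at most $P$ sets $Z_j$. Suppose that for each $j$ there are a compact box $\square_j\subset\R^{m+1}$, a polynomial $\Phi^j$ and a rational map $B_j:\square_j\to[-1,1]^P$ without poles, of degrees at most $P$, such that every $(\omega,r)\in Z_j$ satisfies $\omega\in\square_j$, $\abs{\Phi(\omega)-\Phi^j(\omega)}\le\eta$ and
\begin{equation}\label{near}
 \abs{\partial_v\Phi^j(\omega)-rv_s}\le\eta\abs{\partial_vB_j(\omega)}\qquad\text{for all }v\in\R^{m+1}.
\end{equation}
Then, for $s$ outside a set of measure at most $P^{C_*}\eta/\rho$, no connected subset of $\{(t,r):(t,s,r)\in Z\}$ contains two points whose coordinates $r$ differ by $\rho$ or more.
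\end{lemma}
\begin{proof}
In this proof, $C$ depends only on $m$. Call a set, or a function, \emph{simple} if it is defined by a first-order formula with at most $C$ real variables, free or quantified, involving at most $P^C$ polynomials of degree at most $P^C$. For a fixed number of variables, the size of a cylindrical algebraic decomposition is polynomial in the number and the degrees of the polynomials \cite[Chapter 11]{BPR}. Thus a simple subset of $\R$ is a union of at most $P^C$ points and intervals.

We use two consequences. First, in a simple family of nonempty compact sets, the lexicographically smallest point is a simple function of the parameter. Second, differentiability and the sign of a derivative are first-order conditions. So the domain of a simple function of one variable splits into at most $P^C$ points and intervals on which the function is $C^1$ and monotone. In particular, a simple curve $\tau\mapsto\omega(\tau)\in\square_j$ is piecewise $C^1$, with at most $P^C$ pieces, and
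\begin{equation}\label{length}
 \int\Bigl|\frac d{d\tau}B_j(\omega(\tau))\Bigr|\,d\tau\le P^C.
\end{equation}

Choose $r_0$ such that $\abs r\le r_0$ on $Z$. Let $Z_j'\supset Z_j$ be the compact simple set of all $(\omega,r)\in\square_j\times[-r_0,r_0]$ that satisfy \eqref{near}.

Fix $s$ and $j$. For each value $\tau$ taken by $\Phi^j$ on the slice of $Z_j'$ at $s$, select a point $\omega(\tau)=(t(\tau),s)$ where it is taken, in a simple way. Applying \eqref{near} with $v=\omega'(\tau)$ gives $1\le\eta\abs{(B_j\circ\omega)'}$. By \eqref{length}, these values form at most $P^C$ points and intervals of total length at most $P^C\eta$. Hence the values of $\Phi$ on the slice of $Z$ lie in a set of measure at most $P^C\eta$. On a connected subset of the slice, the oscillation of $\Phi$ is therefore at most $P^C\eta$.

It follows that every exceptional $s$ belongs to one of at most $P^2$ simple sets $S_{ij}$, defined as follows. We have $s\in S_{ij}$ if there are $(t_1,s,r_1)\in Z_i'$ and $(t_2,s,r_2)\in Z_j'$ such that
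\[
 r_2-r_1\ge\rho,\qquad\abs{\Phi^j(t_2,s)-\Phi^i(t_1,s)}\le P^C\eta.
\]
Select these points as simple functions of $s\in S_{ij}$. Let $\omega_l(s)=(t_l(s),s)$ and $f(s)=\Phi^j(\omega_2(s))-\Phi^i(\omega_1(s))$. By \eqref{near}, on each of the $C^1$ pieces,
\[
 f'\ge\rho-\eta\abs{(B_i\circ\omega_1)'}-\eta\abs{(B_j\circ\omega_2)'}.
\]
We integrate over the pieces, of which there are at most $P^C$, and use \eqref{length} and $\abs f\le P^C\eta$. This gives $\rho\abs{S_{ij}}\le P^C\eta$.
\end{proof}

We can now fix the parameters. Let $\kappa:=C_*(2N+m+2)+4$. Choose a \emph{non-integer} number $\mu$, and then the integer $M$, such that
\begin{equation}\label{param}
 \mu>\frac{2(\kappa+4)}\gamma,\qquad\mu>N+2+\frac6{p-1},\qquad M>\mu+\kappa.
\end{equation}
There is no circularity, because $C_*$ and $\gamma$ do not depend on $M$. We set
\[
 \delta:=\e_0^\kappa,\qquad\rho:=\e_0^\mu.
\]

\subsection{The almost critical points of $\Phi$}
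We return to the function $\Phi$ of \eqref{Phi}. The following lemma is where hypothesis (a) or (b) is needed.

\begin{lemma}\label{LemTame}
Let $C_1>0$. For $s$ outside a set of measure $o(1)$, the values of $\partial_s\Phi$ at two points of a connected subset of $\{t\in D:\abs{\nabla_t\Phi(t,s)}\le C_1\rho\}$ differ by less than $\rho$.
\end{lemma}
\begin{proof}
There is nothing to prove if $m=0$. If $m=1$, let
\[
 f(t,s):=\rho^{-1}\partial_t\Phi=\sum_{j=0}^M\e_0^{j-\mu}s^j\Phi_j'(t).
\]
For an exceptional $s$, we have $\int_D\mathbf 1_{\{\abs f\le C_1\}}\abs{\partial_sf}\,dt\ge1$. The measure of the exceptional set is thus at most
\[
 \int_D\Bigl(\int_1^2\mathbf 1_{\{\abs f\le C_1\}}\abs{\partial_sf}\,ds\Bigr)dt.
\]
The inner integral is at most $2MC_1$, since $f$ is a polynomial of degree at most $M$ in $s$. Fix $t$. As $\mu$ is not an integer, either $\abs f\to\infty$ or $\partial_sf\to0$, uniformly in $s$. In both cases the inner integral tends to $0$. We conclude by dominated convergence.

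In case (b), the inequality $\abs{\nabla_t\Phi}\le C_1\rho$ implies $\abs{\nabla A(t)}\le C\e_0$. Hence $\abs t\le h:=\e_0^{1/(2q)}$. Let $\square_1=[-h,h]^m\times[1,2]$ and $B_1(t,s)=(t/h,s/2)$. Replace each $\Phi_j$ by its Taylor polynomial at $0$, of a large fixed degree. This gives a polynomial $\Phi^1$ of bounded degree such that $\norm{\Phi-\Phi^1}_{C^1(\square_1)}\le\rho h$. The set
\[
 Z=\bigl\{(\omega,\partial_s\Phi(\omega)):\abs{\nabla_t\Phi(\omega)}\le C_1\rho\bigr\}
\]
satisfies the hypotheses of Lemma~\ref{LemSard} with $P$ bounded and $\eta=C\rho h$. The exceptional set has measure $O(h)$.
\end{proof}

\subsection{The almost zeros of $X_0$}
For $K>1$, let $\mathcal C_s$ be the compact set of all $(t,z)\in D\times\mathcal Z_1$ such that
\begin{equation}\label{Cs}
 \rho\le\abs z^2\le K\rho,\qquad\abs{Qz}\le\delta\abs z,\qquad\abs{\nabla_t\Phi+\tfrac12\ip{\nabla_tQ\,z}z}\le\delta\rho.
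\end{equation}

\begin{proposition}\label{PropSep}
There is $K>1$ such that, for $s$ outside a set of measure $o(1)$, no connected subset of $\mathcal C_s$ meets both $\{\abs z^2=\rho\}$ and $\{\abs z^2=K\rho\}$.
\end{proposition}
\begin{proof}
Define
\[
 r(\omega,z):=\partial_s\Phi+\tfrac12\ip{\partial_sQ\,z}z.
\]
On $\mathcal C_s$ we have $\abs{\nabla_t\Phi}\le C_1\rho$, where $C_1$ depends on $K$. For small $\e_0$, \eqref{mono} therefore gives
\[
 c\abs z^2\le\ip{\partial_sQ\,z}z\le C'\abs z^2\qquad\text{on }\mathcal C_s,
\]
with $c$ and $C'$ independent of $K$. Fix $K:=(C'+4)/c$. Suppose that $s$ is not exceptional for Lemma~\ref{LemTame} and that a connected subset of $\mathcal C_s$ meets both spheres. Between the inner and the outer sphere, $r$ increases by at least $\frac12(cK-C')\rho-\rho=\rho$. It thus suffices to apply Lemma~\ref{LemSard} to
\[
 Z:=\{(t,s,r(t,s,z)):s\in[1,2],\ (t,z)\in\mathcal C_s\}.
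\]

Cover $\Pi$ by $O(\e_0^{-m-1})$ cubes $\square_j$ of side $\e_0$. All derivatives of $\Phi$ and $Q$ are uniformly bounded. So there are Taylor polynomials $\Phi^j$ and $Q^j$, of a fixed degree, which approximate them within $\delta\rho$ in $C^1(\square_j\cap\Pi)$. The matrix $Q^j$ is real and symmetric. Hence the matrix
\[
 \mathsf B:=\delta\,(Q^j+\mathrm i\delta)^{-1}
\]
has norm at most $1$, and its entries in an orthonormal basis are rational functions of degree $O(\e_0^{-N})$. Let the components of $B_j$ be the real and imaginary parts of these entries, together with the coordinates of $\omega$ divided by a large constant.

Differentiating $\mathsf B$, we find
\[
 \partial_vQ^j=-\delta^{-1}(Q^j+\mathrm i\delta)\,\partial_v\mathsf B\,(Q^j+\mathrm i\delta).
\]
Let $(t,z)\in\mathcal C_s$ with $\omega\in\square_j$. Then $\abs{Q^jz}\le2\delta\abs z$, so $\abs{(Q^j\pm\mathrm i\delta)z}^2\le5\delta^2\abs z^2$. Consequently,
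\begin{equation}\label{key}
 \abs{\ip{\partial_vQ^j\,z}z}\le5\delta\norm{\partial_v\mathsf B}\abs z^2.
\end{equation}
On the other hand,
\[
 \partial_v\Phi-rv_s=v_t\cdot\bigl(\nabla_t\Phi+\tfrac12\ip{\nabla_tQ\,z}z\bigr)-\tfrac12\ip{\partial_vQ\,z}z.
\]
Together with \eqref{Cs} and \eqref{key}, this gives \eqref{near} with $\eta=C\delta\rho$. Note that the variable $z$, whose dimension is unbounded, does not appear in \eqref{near}.

For small $\e_0$, Lemma~\ref{LemSard} applies with $P=\lceil\e_0^{-(2N+m+2)}\rceil$. The exceptional set has measure at most $CP^{C_*}\delta=O(\e_0^4)$.
\end{proof}

\subsection{The degree}

\begin{proposition}\label{PropZero}
For $s$ outside a set of measure $o(1)$, the field $X$ has a zero $(t,z)$ with $t\in D$ and $\abs z^2\le K\rho$.
\end{proposition}
\begin{proof}
Let $s$ satisfy the conclusion of Proposition~\ref{PropSep}. In a compact metric space, two closed sets that are not joined by a connected set are separated by a set that is both open and closed. So there is such a subset $\mathcal C'$ of $\mathcal C_s$ which contains all the points of $\mathcal C_s$ with $\abs z^2=\rho$ and none with $\abs z^2=K\rho$. Intersecting $\mathcal C'$ with its image under $(t,z)\mapsto(t,-z)$, we may assume that it is symmetric.

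For small $\e_0$, the first component of $X_0$ has norm at least $c$ on $\partial D\times\{\abs z^2\le K\rho\}$. Thus $\mathcal C_s$ does not meet this set. Let $\Omega$ be the union of $\operatorname{int}D\times\{\abs z^2<\rho\}$ and of a small symmetric open neighbourhood of $\mathcal C'$. Then $\partial\Omega\cap\mathcal C_s=\emptyset$, and $\abs z^2\le K\rho$ on $\overline\Omega$. At each point of $\partial\Omega$, either the first component of $X_0$ has norm greater than $\delta\rho$, or the second has norm greater than $\delta\sqrt\rho$. By \eqref{XX0} and \eqref{param},
\[
 X-X_0=\bigl(o(\delta\rho),\,o(\delta\sqrt\rho)\bigr)\qquad\text{on }\overline\Omega.
\]
Hence $\deg(X,\Omega,0)=\deg(X_0,\Omega,0)$.

We show that this degree is odd by the argument of Borsuk's theorem. The field $X_0$ commutes with $(t,z)\mapsto(t,-z)$. Add a small linear function of $t$ to $\Phi$, so that its critical points in $D$ become nondegenerate. Add a small multiple of the identity to $Q$, so that it is invertible at these points. The zeros of $X_0$ with $z=0$ are now nondegenerate. Their number has the parity of $\deg(\nabla_t\Phi,D,0)=\deg(\nabla A,D,0)$, so it is odd. The involution acts freely on $\{z\ne0\}$. After a small equivariant perturbation supported there, the other zeros are nondegenerate and come in pairs. The degree is therefore odd, and $X$ vanishes somewhere in $\Omega$.
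\end{proof}

\section{Barrier functions and conclusion}\label{sec:bar}

Let $(t,z)$ be given by Proposition~\ref{PropZero}. Write $\hat z=(\varphi,\lambda)$, $\zeta=\varphi\circ\Psi^{-1}$ and $u=U+\zeta$. Then $\norm{\hat z}\le C\sqrt\rho$, and both $\nabla_t\F$ and $\nabla_z\F$ vanish at $(\omega,\hat z)$. By \eqref{XX0} and \eqref{Phi}, $\nabla A(t)=O(\e)$.

\begin{lemma}\label{LemMult}
For small $\e_0$, we have $\e a+\lambda=0$, and $u$ solves \eqref{Pe}.
\end{lemma}
\begin{proof}
The equation $\nabla_z\F=0$ gives
\[
 \ell(\zeta)=0,\qquad\e^{-n}I_\e'(u)=-(\e a+\lambda)\cdot\ell.
\]
In particular $u$ and $\varphi$ belong to $H^2_{\rm loc}$. Keeping $\varphi$ fixed, we can therefore differentiate $u=U+\varphi\circ\Psi^{-1}$ with respect to $t$ in $\mathcal H$. The equation $\nabla_t\F=0$ becomes
\[
 \sum_i(\e a_i+\lambda_i)\Bigl(\partial_{t_j}\bigl[\ell_i(\varphi\circ\Psi^{-1})\bigr]-\ell_i(\partial_{t_j}u)\Bigr)=0,\qquad j=1,\dots,m.
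\]
The first term in the parenthesis is $O(\norm\varphi)$. Moreover,
\[
 \partial_{t_j}u=\bigl(\partial_{t_j}(U\circ\Psi)\bigr)\circ\Psi^{-1}-\bigl((\partial_{t_j}\Psi)\circ\Psi^{-1}\bigr)\cdot\nabla u.
\]
By \eqref{Psi}, \eqref{Poh} and $(A_1)$, it follows that
\[
 \e\,\ell_i(\partial_{t_j}u)=-\mathcal E\ip{Y_i}{\partial_{t_j}\iota_t}+o(1)=-\mathcal E\delta_{ij}+o(1).
\]
The matrix of the system is thus invertible, and $\e a+\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThMain}]
By Lemma~\ref{LemMult}, $\abs{\e a}=\abs\lambda\le C\sqrt\rho$. Lemmas~\ref{LemProfile} and~\ref{LemSigma} then show that $U$ solves \eqref{Pe} up to an error which is uniformly $O(\sqrt\rho)$. Hence, in a fixed neighbourhood of $\overline\Lambda$,
\[
 \abs{\e^2\Delta\zeta}\le C\abs\zeta+C\sqrt\rho.
\]
Local elliptic estimates on balls of radius $\e$ give, in a smaller neighbourhood of $\overline\Lambda$,
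\begin{equation}\label{sup}
 \abs\zeta\le C\e_0^{-k/2}\norm\zeta+C\sqrt\rho\le C\e_0^{(\mu-k)/2}.
\end{equation}
In particular, $u\le\Theta_0$ in $\Lambda$ and $u\not\equiv0$. Testing \eqref{Pe} with $u_-$ shows that $u\ge0$, and the strong maximum principle gives $u>0$.

Near $\partial\Lambda$ we have $u=\zeta$. By \eqref{sup}, there is $c_\e=C\e_0^{(\mu-k)/2}$ such that $u<c_\e W$ there. Let $v=(u-c_\e W)_+$ outside $\Lambda$ and $v=0$ in $\Lambda$. On $\{v>0\}$ we have $c_\e W\le u$ and $c_\e\abs{\nabla W}\le Cu/(1+\abs x)$. Thus $v\in\mathcal H$, and by truncation $v$ may be used as a test function in the inequality of Lemma~\ref{LemW}. Outside $\Lambda$, \eqref{Lip} gives $g(x,u)\le C\e_0^3(1+\abs x)^{-2}u$. Subtracting $c_\e$ times the inequality for $W$ from \eqref{Pe}, we obtain, for small $\e_0$,
\[
 \int_{\R^N}\e^2\abs{\nabla v}^2+Vv^2\le C\e_0^3\int_{\R^N}\frac{v^2}{(1+\abs x)^2}.
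\]
By \eqref{Hardy}, $v=0$. In view of \eqref{param}, we have therefore
\[
 u\le c_\e W\le\e_0^{1+3/(p-1)}W\le\Theta\qquad\text{outside }\Lambda.
\]
So $g(x,u)=u^p$ everywhere, and $u$ solves \eqref{NLS}.

We take $u_\e=u$, $t_\e=t$ and $\Sigma_\e=\Sigma_{t,\e}$. The decay estimate has just been proved, and it shows with \eqref{sup} that $\zeta=O(\e)$ uniformly in $\R^N$. Since $U=\chi w+O(\e)$ uniformly, $u_\e$ concentrates on $\Sigma_\e$. The solution exists for all $s\in[1,2]$ outside a set of measure $o(1)$, and hence for all $\e$ in a set of density one.
\end{proof}

\end{document}
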